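\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Blow-up profile and rate]{Blow-up profile and rate for the quantum Boltzmann--Bose equation without angular cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the homogeneous isotropic Boltzmann--Bose equation for the potential $|y|^{-p}$, $1<p<3/2$, without angular cutoff. We classify the solutions starting in a neighbourhood of the Bose--Einstein distributions whose size does not shrink as the fugacity tends to one. Each solution either converges to equilibrium or blows up at a finite time $t_*$ with the Rayleigh--Jeans profile $T_*/(\frac12|v|^2+\la(t)^2)$. Below the critical temperature the second case always occurs. For $p$ close to the Coulomb value $1$, we prove $\la(t)=j(t_*-t)+o(t_*-t)$, with $j>0$ on an open set of data. This gives a stable blow-up with the exact rate $(t_*-t)^{-2}$.
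\end{abstract}
\maketitle

\noindent{\sl\small AMS Subject Classification (2020):} 35Q20, 35B44, 82C40.

\section{Introduction}

A spatially homogeneous gas of weakly interacting bosons obeys the equation of Nordheim \cite{No} and Uehling--Uhlenbeck \cite{UU},
\begin{equation}\label{BBE}
\partial_tF=\int_{\mathbb R^3\times\mathbb S^2}B\,\big(F'F'_*(1+F)(1+F_*)-FF_*(1+F')(1+F'_*)\big)\dd\mathbf n\dd v_*.
\end{equation}
Here $v',v'_*=\frac12(v+v_*\pm|v-v_*|\mathbf n)$, and the pair potential $\phi$ enters through
$B=|v-v_*|(\hat\phi(|v-v'|)+\hat\phi(|v-v'_*|))^2$; see \cite{ESY}. In this model, Bose--Einstein condensation is expected to begin with the blow-up of a bounded solution. This paper determines what happens to the stability of equilibria at the critical temperature, and what the singularity looks like, for long-range potentials.

\subsection{Potential function and the isotropic equation}
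We take $\phi(y)=|y|^{-p}$ with $1<p<3/2$, and put
\[
s=2-p\in(\tfrac12,1),\qquad k=\tfrac{2s-1}4\in(0,\tfrac14),\qquad\text{so that }1+s=\tfrac32+2k .
\]
Then $\hat\phi(\xi)=C|\xi|^{-1-s}$, and $B$ has a non-integrable angular singularity of order $2s$. We consider functions of the energy $x=|v|^2/2$ and write $\ip f\psi=\int_0^\infty f\psi\sqrt x\dd x$. Order the four energies of a collision as
\[
x_1=x,\quad x_2=x+\delta,\quad x_3=x+\eta,\quad x_4=x+\delta+\eta,\qquad 0<\delta<\eta .
\]
Write $u_i=u(x_i)$, $\Delta u(x)=u(x+\delta)-u(x)$ and $Su=\Delta u(x_3)-\Delta u(x_1)$. Up to a constant factor in time, \eqref{BBE} becomes
\begin{equation}\label{eq}
\partial_tF=Q(F),\qquad \ip{Q(F)}\psi=\int q(F,1+F,F)\,S\psi\dd\Sigma,
\end{equation}
where $\mathrm d\Sigma=\Phi\dd x\dd\delta\dd\eta$ and
\[
q(a,b,c)=a_4b_3\,\Delta c(x_1)-a_2b_1\,\Delta c(x_3).
\]
Note that $q(F,1+F,F)=F_2F_3(1+F_1)(1+F_4)-F_1F_4(1+F_2)(1+F_3)$.

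For hard spheres the reduced kernel is a multiple of $\sqrt{x_1}$. Moreover, given the energies, the momentum transfers $r_i=|v_i-v_1|/\sqrt2$, $i=2,3$, are uniformly distributed on $[\sqrt{x_i}-\sqrt{x_1},\sqrt{x_i}+\sqrt{x_1}]$; cf.\ \cite{CL}. So $\Phi$ is $2\sqrt{x_1}$ times the mean of $(r_2^{-1-s}+r_3^{-1-s})^2$. It is homogeneous of degree $-\frac12-s$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{Phi}
1\le\frac{\Phi}{\Phi_0}\le1+C\Big(\frac\delta\eta\Big)^{1/2},\qquad
\Phi_0(x,\delta):=\int_{\sqrt{x+\delta}-\sqrt x}^{\sqrt{x+\delta}+\sqrt x}\frac{\mathrm dr}{r^{2+2s}}\sim\frac{\sqrt x\,(x+\delta)^s}{\delta^{1+2s}} .
\end{equation}

\subsection{Earlier work}
For inverse power laws without cutoff, Zhou \cite{Zh} proved global stability of equilibria with small fugacity $\rho$, in the inhomogeneous setting. Our starting point is the work of Yang--Zhou \cite{YZ}. They proved a coercivity estimate for all $\rho<1$ and outlined the resulting stability theorem, in a neighbourhood that shrinks like a power of $1-\rho$.

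Blow-up and condensation of isotropic solutions for hard spheres are due to Escobedo--Vel\'azquez \cite{EV1,EV2}; see also Lu \cite{Lu2}. Other bounded scattering amplitudes are treated by Cai--Lu \cite{CL} and Luo--Liu \cite{LL}. These proofs do not identify a profile or a rate. For hard spheres, numerical work \cite{LLPR,ST} indicates a self-similar singularity close to $x^{-1.23}$, and Bandyopadhyay--Vel\'azquez \cite{BV} obtained estimates on the rate. For the wave kinetic equation, Escobedo--Menegaki \cite{EM} proved stability of the nonsingular Rayleigh--Jeans states.

The work closest to our conclusions concerns the Fokker--Planck model of bosons in a heat bath. For that model, Sopik--Sire--Chavanis \cite{SSC} found by formal asymptotics that the square root of the chemical potential vanishes linearly in time, and Hopf \cite{Ho} proved a universal spatial profile. Nearly thermal particle cascades for long-range forces were proposed by Skipp--L'vov--Nazarenko \cite{SLN}. We know of no earlier proof of a blow-up profile or an exact rate for \eqref{BBE}, for any kernel.

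\subsection{Equilibrium and the norms}
Let
\[
M_{\la,T}(x)=\big(e^{(x+\la^2)/T}-1\big)^{-1},\qquad m=m_\la=M_{\la,1}(1+M_{\la,1}).
\]
The fugacity is $\rho=e^{-\la^2/T}$. There is a unique equilibrium with the same mass and energy as a given datum \cite{Lu1}. It consists of $M_\infty=M_{\la_\infty,T_\infty}$ and a Dirac mass $N_c\ge0$ at $x=0$, with $\la_\infty N_c=0$. The temperature is below the critical one exactly when $N_c>0$. Our data belong to
\[
\mathcal U_\ep=\Big\{F_0=\frac1{e^{g_0}-1}:\ g_0\in C^2[0,\infty),\ 0<g_0(0)<\tfrac1{20},\ \|g_0'-1\|_\infty+\|g_0''\|_\infty<\ep\Big\}.
\]
No relation between $g_0(0)$ and $\ep$ is imposed. We shall see that $T_\infty=1+O(\ep)$. The symmetry $F\mapsto F(T_\infty^{s-1}t,T_\infty x)$ therefore lets us assume $T_\infty=1$, at the cost of replacing $\ep$ by $C\ep$.

For $0\le\la\le1/4$ put $\ell(x)=\min\{x,1\}$ and $A=A_\la=1+(x+\la^2)^{-1}$, so that $m\sim A^2e^{-x}$. We measure densities $f$ and test functions $\psi$ by
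\[
|f|_\la^2=\int_0^\infty\ell^{-2k}A^{-1}e^{x}[f]^2\dd x,\qquad
|\psi|_{*}^2=\int_0^\infty\ell^{-2k}A^{3}e^{-x}[\psi]^2\dd x\sim|m\psi|_\la^2,
\]
where
\[
[u]^2(x)=u(x)^2+\ell(x)^{2s}\int_0^{\ell(x)}(\Delta u(x))^2\delta^{-1-2s}\dd\delta .
\]
The space $\V=\{f:|f|^2_\la+\ip f{f/m}<\infty\}$ is the same for all $\la>0$. Let $\V'$ be the dual of $\{\psi:m\psi\in\V\}$. A \emph{solution} is a function in $C([0,t_*);\V)\cap C^1([0,t_*);\V')$ that satisfies \eqref{eq}. Constants in $\ls$ and $\sim$ may depend on $p$, but never on $\la$ or $\ep$.

\subsection{Main results}

\begin{thm}\label{thm1}
Let $1<p<3/2$. There is $\ep_0=\ep_0(p)>0$ such that every $F_0\in\mathcal U_\ep$, $\ep\le\ep_0$, has a unique maximal solution. It is nonnegative, conserves mass and energy, and can be written as $F=M_{\la(t),T(t)}+f$ with $\la(t)>0$ and
\begin{equation}\label{stab}
\sup_{t<t_*}\big(|f|_{\la}+|\la-\la_\infty|+|T-1|\big)+\Big(\int_0^{t_*}|f|_\la^2\dd t\Big)^{1/2}\ls\ep,\qquad |f|\ls\ep^{2k}(1+M_{\la,T}).
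\end{equation}
One of the following holds.
\begin{enumerate}
\item[(i)] $t_*=\infty$, $N_c=0$, and $\ip{|F(t)-M_\infty|}{1+x}\to0$.
\item[(ii)] $t_*<\infty$, $T(t)\to T_*$, $\la(t)\ls\ep(t_*-t)^{\frac{1+2s}{4+4s}}$, and
\begin{equation}\label{profile}
F(t,x)=\frac{T_*+o(1)}{x+\la(t)^2}\qquad\text{as }(t,x)\to(t_*,0).
\end{equation}
Moreover $\ip{|F(t)-F^*|}{1+x}\to0$ for a function $F^*$ with $xF^*(x)\to T_*$ as $x\to0$.
\end{enumerate}
Case {\rm(i)} occurs if $\la_\infty\ge C\ep$. Case {\rm(ii)} occurs if $N_c>0$, and then $t_*\ls\ep^2/N_c^2$.
\end{thm}

\begin{thm}\label{thm2}
There is $p_0\in(1,3/2)$ such that the following holds for $1<p<p_0$, with a smaller $\ep_0(p)$ and some $\nu=\nu(p)>0$.
\begin{enumerate}
\item[(i)] Every solution in case {\rm(ii)} of Theorem \ref{thm1} satisfies
\[
\la(t)=j\,(t_*-t)+O\big((t_*-t)^{1+\nu}\big)\qquad\text{for some }j\ge0 .
\]
\item[(ii)] Let $\xi_0\in C_c^\infty(0,\infty)$ satisfy $\ip{m_0\xi_0}1=\pi$ and $\ip{m_0\xi_0}x=0$. Take any $\mu\in(0,1)$ outside a countable set depending on $\xi_0$, and then $\ep$ small enough. The solution with
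\[
g_0=\ep^2\mu^2+x-\ep\xi_0
\]
blows up with $j>0$. So do all solutions with data close to it in the norm $|g(0)|+\|g'\|_\infty+\|g''\|_\infty$. For these solutions
\[
(t_*-t)^2F\big(t,(t_*-t)^2y\big)\longrightarrow\frac{T_*}{y+j^2}\qquad\text{uniformly in }y>0 .
\]
\end{enumerate}
\end{thm}

\begin{rmk}
A self-similar solution with the tail $1/x$ would have $\la\sim(t_*-t)^{1/(2+2s)}$. The blow-up in Theorem \ref{thm1} is faster, so it is of type II. No Dirac mass is present at $t_*$. The profile \eqref{profile} holds less mass than $T_*/x$ by the amount $\pi T_*\la$. Theorem \ref{thm2} says that this deficit is filled at an asymptotically constant rate, as predicted in \cite{SSC} for the Fokker--Planck model.
\end{rmk}

\begin{rmk}
The data in Theorem \ref{thm2}(ii) have $N_c=\pi(1-\mu)\ep+o(\ep)$, so they blow up for every $1<p<3/2$. In the norm of $\mathcal U_\ep$, the stability radius of the equilibrium with fugacity $\rho\to1$ is therefore of exact order $(1-\rho)^{1/2}$.
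\end{rmk}

\begin{rmk}
Isotropy and the condition $p<3/2$ are used throughout. We do not compute $p_0$, and we do not continue the solution beyond $t_*$.
\end{rmk}

The proofs rest on three observations.
\begin{enumerate}
\item Choose $\la$ and $T$ by fitting $F$ at energies $x\sim\la^2$, instead of by orthogonal projection. Then the Dirichlet form is equivalent to $|f|_\la^2$ uniformly in $\la$. Since $k>0$, this norm also controls the nonlinear terms.
\item We then need $|f|_\la$ to be small at each time, although the operator depends on $\la$ in a singular way. Decay of $f$ at small energies makes this dependence H\"older continuous, which gives regularity in time. Regularity in time, in turn, gives decay at small energies. The two estimates close.
\item The available decay is limited by the zeros of a Mellin symbol; cf.\ \cite{EMV} for this tool in the hard sphere case. As $p\to1$ the symbol becomes a rational function, and the resulting decay is enough to differentiate $\la$ at $t_*$.
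\end{enumerate}

\section{Estimates of the collision operator}

Fix $0<\theta<2k$. Let $\chi$ be a smooth cutoff with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\chi_R=\chi(\cdot/R)$. Multiplication by a function $b$ with $|b|+\ell|b'|\ls1$ is bounded in both norms, and $|f|_\la$ increases with $\la$. Put
\[
\hat A=A(\ell A)^{k-1/2},\qquad\text{so that }A\ls\hat A\ls1/\ell .
\]
As $s>1/2$, the Sobolev inequality on intervals of length $\ell(x)$ gives
\begin{equation}\label{emb}
|f(x)|\ls\ell^{k-1/2}A^{1/2}e^{-x/2}|f|_\la=\hat AA^{-k}e^{-x/2}|f|_\la .
\end{equation}
The linearized operator $\LL=-DQ(M_{\la,1})$ is given by
\[
\ip{\LL f}\psi=\E(f/m,\psi),\qquad\E(h,\psi)=\int Sh\,S\psi\dd\Lambda,\qquad\mathrm d\Lambda=(m_1m_2m_3m_4)^{1/2}\dd\Sigma .
\]
We write $\E(h)=\E(h,h)$.

\subsection{Upper bounds}
Call $b$ a \emph{background} if $|b|+|b'|/A\ls Ae^{-3x/4}$. Examples are $M_{\la',T}$ and $\partial_TM_{\la',T}$ for $\la'\ge\la$ and $T$ near $1$. Call $\alpha$ a \emph{coefficient} if $|\alpha|\ls\hat Ae^{-x/2}$ and $\int_1^\infty\alpha^2e^x\dd x\ls1$. Backgrounds are coefficients, and so are functions with $|\alpha|_\la\le1$. For a coefficient $\alpha\ge0$ define
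\begin{align*}
\D f(x)&=|\Delta f(x)|+\ell(\delta)\big(\hat A(x+\delta)|f(x)|+\hat A(x)e^{\delta/2}|f(x+\delta)|\big),\\
\D^*\psi(x)&=|\Delta\psi(x)|+\ell(\delta)A(x+\delta)|\psi(x+\delta)|,\\
\qq(f)&=\hat A_3\alpha_4\,\D f(x_1)+\hat A_1\hat A_2e^{-x_2/2}\,\D f(x_3).
\end{align*}
For a suitable $\alpha$ we have
\begin{equation}\label{maj}
|q(a,b,c)|\ls\qq(f)
\end{equation}
in two cases, in both of which $b=1$ is also allowed. In the first, $c=f$ and $a,b$ are coefficients; this case is immediate. In the second, $c$ is a background, one of $a,b$ equals $f$, and the other is a coefficient. It follows from
\[
|\Delta c(x_1)|\ls\ell(\delta)A_1A_2e^{-x_1/2},\qquad|\Delta c(x_3)|\ls\ell(\delta)e^{\delta/2}A_3A_4e^{-5x_4/8},
\]
where we used $x_4\le2x_3$.

\begin{lem}\label{upper}
With $\Upsilon=A_1/A_4$,
\[
\int\Upsilon^\theta\,\qq(f)\,\big(\D^*\psi(x_1)+\D^*\psi(x_3)\big)\dd\Sigma\ls|f|_\la|\psi|_* .
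\]
\end{lem}

\begin{proof}
Apply the Cauchy--Schwarz inequality with the weight $\Omega=A_1A_2\hat A_3^2e^{-x_1/4-x_4}$ on the terms with $\psi$, and $\Omega^{-1}$ on those with $f$. There are four integrals to bound.

For the two based at $x_1$ we integrate in $\eta$, using
\[
\int_\delta^\infty\hat A_3^2A_4^{-\theta}e^{-x_4}\dd\eta\ls A_2^{1-\theta}e^{-x_2},\qquad
\int_\delta^\infty\alpha_4^2A_4^{-\theta}e^{x_4}\dd\eta\ls A_2^{1-\theta}.
\]
It remains to prove
\begin{equation}\label{lowpair}
\begin{split}
\iint\Phi_0\,(A_1/A_2)^\theta A_1A_2^2\,e^{-x_1/4-x_2}(\D^*\psi)^2\dd x\dd\delta&\ls|\psi|_*^2,\\
\iint\Phi_0\,(A_1/A_2)^\theta A_1^{-1}e^{x_1/4}(\D f)^2\dd x\dd\delta&\ls|f|_\la^2 .
\end{split}
\end{equation}
For $\delta<\ell_1$ we have $A_1\sim A_2$ and $\Phi_0e^{-x_1/4}\ls\ell_1^{2s-2k}\delta^{-1-2s}$, so this part is bounded by the definition of the norms. For $\delta\ge\ell_1$ we treat the values at $x_1$ and at $x_2$ separately. We have $A_1/A_2\ls\ell_2/\ell_1$ and $A_1^{-1}(1+\ell(\delta)^2\hat A_1^2)\ls A_2^{-1}\ell_2/\ell_1$. The claim then follows from two consequences of \eqref{Phi}, the second at fixed $x_2$:
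\[
\int_{\delta\ge\ell_1}\Phi_0\Big(\frac{\ell_2}{\ell_1}\Big)^{\theta}e^{-x_1/4}\dd\delta\ls\ell_1^{-2k},\qquad
\int_{\delta\ge\ell_1}\Phi_0\Big(\frac{\ell_2}{\ell_1}\Big)^{1+\theta}e^{-x_1/4}\dd x_1\ls\ell_2^{-2k}.
\]

For the two integrals based at $x_3$ we integrate in $x_1$ at fixed $(x_3,\delta)$. The function $\ell A$ is bounded and, up to a constant, increasing. Hence
\[
A_1A_2\ls\frac{(\ell_3A_3)^2}{\ell_1\ell_2},\qquad\frac{\hat A_1^2\hat A_2^2}{A_1A_2}\ls\frac{(\ell_3A_3)^{4k}}{\ell_1\ell_2}.
\]
Since $x_1^{-1/2}x_2^{s-1}\le x_1^{2k-1}$ and $\theta<2k$,
\[
\int_0^{x_3-\delta}\frac{\Phi_0\Upsilon^\theta}{\ell_1\ell_2}e^{-x_1/4}\dd x_1\ls\ell_3^{2k}(1+\delta)^s\delta^{-1-2s}.
\]
So the two integrals are bounded by the two terms of
\[
\iint_{\delta<x}\ell^{2s-2k}\frac{(1+\delta)^s}{\delta^{1+2s}}\Big(A^3e^{-x-\delta}(\D^*\psi)^2+A^{-1}e^x(\D f)^2\Big)\dd x\dd\delta,
\]
and these are $\ls|\psi|_*^2$ and $\ls|f|_\la^2$ respectively.
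\end{proof}

Call a positive nonincreasing weight $w$ \emph{admissible} if $|w'|\ls Aw$ and $w(x)/w(y)\ls(A(x)/A(y))^\theta$ for $x<y$. Then $|\Delta w(x)|\ls w(x)\ell(\delta)A(x+\delta)$. Hence $w_4\qq(f)\ls\qq(wf)$ and $|S\psi|\ls w_1\sum_{i=1,3}\D^*(\psi/w)(x_i)$, and Lemma \ref{upper} gives
\begin{equation}\label{wt}
\begin{gathered}
\int\qq(f)|S\psi|\dd\Sigma\ls|wf|_\la|\psi/w|_*,\qquad\int w_1\qq(f)|S\psi|\dd\Sigma\ls|wf|_\la|\psi|_*,\\
\int w_4^{-1}\qq(f)|S\psi|\dd\Sigma\ls|f|_\la|\psi/w|_* .
\end{gathered}
\end{equation}
These bounds apply to $\E$, because $|Sh|\dd\Lambda\ls\qq(mh)\dd\Sigma$. They also show that $Q:\V\to\V'$ is a bounded polynomial map. Let $M=M_{\la,T}$ and $|T-1|+|f|_\la+|\tilde f|_\la\ls\ep_1\ll1$. Expanding $q$ gives
\begin{equation}\label{nonlin}
\big|\ip{Q(M+f)-Q(M+\tilde f)+\LL(f-\tilde f)}\psi\big|\ls\ep_1|f-\tilde f|_\la|\psi|_* .
\end{equation}
When $\tilde f=0$, the right side may be replaced by $\ep_1|wf|_\la|\psi/w|_*$.

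\subsection{Lower bounds}
Fix a nonzero function $0\le\zeta\in C_c^\infty(\frac12,1)$. For $\la>0$, say that $f$ is \emph{fitted} if
\begin{equation}\label{fit}
\ip f{\zeta(x/\la^2)}=\ip f{x\zeta(x/\la^2)}=0 .
\end{equation}
Let $\Pi h$ be the affine function for which $m(h-\Pi h)$ is fitted. For $\la=0$ put $\Pi=0$.

\begin{lem}\label{coer}
If $|h|_*<\infty$, then $\E(h)\sim|h-\Pi h|_*^2$.
\end{lem}

\begin{proof}
The upper bound is in Lemma \ref{upper}. For the lower bound we first show that, on $I=[0,1]$,
\begin{equation}\label{local}
\inf_{P\text{ affine}}\|h-P\|_{H^s(I)}^2\ls\int_{x_1,\dots,x_4\in I}(Sh)^2\delta^{-1-2s}\dd x\dd\delta\dd\eta .
\end{equation}
Let $\delta<1/10$. Average the identity $\Delta h(x)=\Delta h(y)\pm Sh$ in $y$ against a smooth probability density supported at distance more than $1/10$ from $x$ and from $\partial I$. The average of $\Delta h(y)$ is $O(\delta\|h\|_{L^2})$. So $\|h\|^2_{H^s}$ is bounded by the right side of \eqref{local} plus $\|h\|_{L^2}^2$. The embedding $H^s(I)\subset L^2(I)$ is compact, and $Sh\equiv0$ only for affine $h$. This proves \eqref{local}.

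Assume $\Pi h=0$ and $\la>0$. Rescale \eqref{local} to $I_X=[X/4,2X]$ for $X=2^n\la^2\le2$, $n\ge0$. We obtain affine functions $P_X$ and numbers $e_X$ with $\sum e_X^2\ls\E(h)$, such that the part of $|h-P_X|_*$ on $I_X$ is at most $e_X$. By \eqref{fit} and the overlap of the intervals, $|P_{\la^2}|\ls\la^{2+2k}e_{\la^2}$ on $I_{\la^2}$ and $|P_{2X}-P_X|\ls X^{1+k}(e_X+e_{2X})$ on $I_X$. Affine functions grow at most linearly, so
\[
X^{-1-k}\sup_{I_X}|P_X|\ls\sum_{Y\le X}(Y/X)^ke_Y .
\]
As $k>0$, Young's inequality controls the part of $|h|_*$ on $[\la^2/4,1]$. For $\la=0$, start the chain at any scale and let that scale tend to $0$.

For $\delta<x<\la^2/4$, average $\Delta h(x)=\Delta h(x_3)-Sh$ over $x_3\in(\la^2/2,\la^2)$. For $x>1$ and $\delta<1/4$, average $\Delta h(x)=\Delta h(x_1)+Sh$ over $x_1\in(1/4,1/2)$; longer jumps are sums of four such jumps. This bounds the difference part of $|h|_*^2$ in both regions by $C\E(h)$. It thus controls the differences between the means of $h$ on neighbouring intervals of length $\ell$. The weights of these intervals decrease geometrically as $x\to0$ and as $x\to\infty$. Summing the differences and using Young's inequality again bounds the $L^2$ part.
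\end{proof}

Let $0<\sigma<\theta$ with $\sigma\ne k$, and let $\la>0$. For $\la^2\le X\le1$ the weight $w_X=\min\{1,X/\ell\}^\theta$ is admissible. Say that $\psi$ is \emph{at scale $X$} if $X/4\le\ell(x+\la^2)\le4X$ on its support. For a density $f$ and a functional $r$ define
\[
W(f)=\sup_XX^{-\sigma}|w_Xf|_\la,\qquad W'(r)=\sup\big\{X^{-\sigma}|\ip r\psi|:\psi\text{ at scale }X,\ |\psi|_*\le1\big\}.
\]
By a dyadic partition of unity, $|\ip r\psi|\ls W'(r)\sum_XX^\sigma|\psi|_{*,X}$, where $|\psi|_{*,X}$ is the norm of the piece at scale $X$. By \eqref{wt}, $W'(\LL f)\ls W(f)$.

\begin{lem}\label{wcoer}
If $\sigma$ is small enough, then
\begin{equation}\label{ell}
W(f)\ls W'(\LL f)\qquad\text{for all fitted }f .
\end{equation}
\end{lem}

\begin{proof}
Let $h=f/m$ and $v=\min\{1,X/\ell\}^{\sigma_0}$ with $\sigma_0\ll\theta$. In each collision, multiply $h$ by $v_1$ and divide $v^2h$ by $v_1$. On the four energies, the functions $b=(v/v_1)^{\pm1}-1$ satisfy
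\[
|b|\ls\sigma_0\Upsilon^{\theta/2},\qquad|\Delta b(x_i)|\ls\sigma_0\Upsilon^{\theta/2}\ell(\delta)A_{i+1}\quad(i=1,3).
\]
Lemma \ref{upper} therefore gives $\E(h,v^2h)=\E(vh)+O(\sigma_0)|vh|_*^2$. Since $vf$ is fitted, we can fix $\sigma_0$ so small that
\begin{equation}\label{small}
|vh|_*^2\ls\E(h,v^2h).
\end{equation}
For $\sigma<\sigma_0$ the right side is $\ls X^\sigma W'(\LL f)|vh|_*$. Finally, $w_X\le v$.
\end{proof}

Whenever \eqref{ell} holds, the weighted form of \eqref{nonlin} yields
\begin{equation}\label{WW}
W(f)\sim W'\big(Q(M_{\la,T}+f)\big)\qquad\text{for fitted $f$ with $|T-1|+|f|_\la$ small.}
\end{equation}

\section{Proof of Theorem \ref{thm1}}

In this section $\theta=k$ and $\sigma$ is small. We put $\gamma=\sigma/(1+s)$.

\subsection{The parameters and local existence}

\begin{lem}\label{par}
Let $M=M_{\la,T}$ and $M'=M_{\la',T'}$, with $T,T'$ near $1$ and $\la^2,\la'^2\le R\le1$. Then
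\begin{equation}\label{bilip}
|\la-\la'|+R^{1/2}|T-T'|\ls|\ip{M-M'}{\chi_R}|+R^{-1}|\ip{M-M'}{x\chi_R}| .
\end{equation}
For $R=1$ we may replace $\chi_R$ by $1$. If $M+f$ has the mass and energy of $F_0$, then
\begin{equation}\label{cons}
|\la-\la_\infty|+|T-T_\infty|+N_c\ls\ip{|f|}{1+x}\ls|f|_\la .
\end{equation}
\end{lem}

\begin{proof}
Write $M-M'=nP$, where $P=P_0+P_1x=(x+\la'^2)/T'-(x+\la^2)/T$. Then $0<n\ls A_\la A_{\la'}e^{-x/2}$, and $n\sim A_\la A_{\la'}$ on $[0,2]$. Thus
\[
\ip{M-M'}{\chi_RP}\gtrsim\frac{P_0^2}{\la+\la'}+P_1^2R^{3/2},
\]
which bounds $P_1$. The bound for $P_0$ follows from $\ip n{\chi_R}\sim(\la+\la')^{-1}$ and $\ip n{x\chi_R}\ls R^{1/2}$. For \eqref{cons} take $M'=M_\infty$. Then $\ip{M-M'}P=N_cP_0-\ip fP$ with $N_cP_0\le0$, and $\ip{M-M'}1=N_c-\ip f1$. The same two steps apply.
\end{proof}

Let $F_0\in\mathcal U_\ep$. After rescaling $x$ by $g_0(0)$, the inverse function theorem gives $T=1+O(\ep)$ and $\la^2=(1+O(\ep))g_0(0)$ for which $f_0=F_0-M_{\la,T}$ is fitted. By \eqref{fit}, the function $g_0-(x+\la^2)/T$ has two zeros in $(0,\la^2)$, and its second derivative is at most $\ep$ in size. So $|f_0|+|f_0'|/A\ls\ep e^{-3x/4}$ and $W(f_0)\ls\ep$. The temperature $T_\infty$ depends continuously on the mass and energy, so \eqref{cons} applies and gives $T_\infty=1+O(\ep)$, as announced.

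For $0<R\le1$ put
\[
\|\psi\|_R^2=\E(\psi)+R^{-1-s}\ip{m\psi}\psi .
\]
For small $\sigma$, and with any $\la\le\la(0)$ in this norm, we claim that
\begin{equation}\label{compat}
|\ip{Q(F_0)}\psi|\ls\ep R^\sigma\|\psi\|_R .
\end{equation}
Indeed $|Sg_0|\le\ep\delta\eta$, so the left side is $\ls\ep\int\delta\eta\,e^{x_4/4}|S\psi|\dd\Lambda$. The measure $\delta^2\eta^2e^{x_4/2}\dd\Lambda$ has density $\ls\ell_1^{2k-1}\delta^{1-2s}e^{-x_4/4}$. Hence the region $\min\{x_1,\delta\}<d$ contributes $\ls\ep d^{c}\E(\psi)^{1/2}$ for some $c>0$. Its complement contributes $\ls\ep d^{-C}\ip{m\psi}\psi^{1/2}$. Take $d$ to be a small power of $R$.

We use the following result from \cite[Sections 8.1 and 8.3]{Lun}. Let $\V\subset\V'$ be dense, let $Q:\V\to\V'$ be smooth, and suppose that $DQ(F)$ generates an analytic semigroup on $\V'$ with domain $\V$ for all $F$ in an open set. Then each datum in this set has a local solution, on a time interval that is locally uniform in the datum. The solution is $C^1$ with values in $\V$ for $t>0$. It is $C^\gamma$ with values in $\V$ up to $t=0$ if $Q(F_0)\in(\V',\V)_{\gamma,\infty}$.

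Near $M_{\la,1}$, Lemma \ref{coer} and \eqref{nonlin} give G\aa rding's inequality
\[
-\ip{DQ(F)g}{g/m}\ge c|g|_\la^2-C_\la\ip g{g/m}.
\]
This implies the generation property. By an energy estimate it also implies uniqueness. The interpolation condition follows from \eqref{compat}. Testing with $1$ and $x$ gives the conservation laws. By the implicit function theorem, $F=M_{\la(t),T(t)}+f$ with $f$ fitted and $\la,T\in C^1$, as long as $|f|_\la$ is small.

We now work on an interval $[0,t_2]$ on which
\begin{equation}\label{boot}
W(f(t))\le\ep_1,
\end{equation}
where $\ep\ll\ep_1\ll1$. By \eqref{cons}, $|T-1|+|\la-\la_\infty|\ls\ep_1$ there. We extend $F$ by $F_0$ to $t<0$. For a closed time interval $J$ with $|J|\le1$ put
\[
\begin{gathered}
R_J=|J|^{1/(1+s)},\qquad\la_J=\min_J\la,\qquad L_J=\operatorname{osc}_J\la,\\
\W_J=\sup_JW(f),\qquad\omega_J=\sup_{t,t'\in J}|f(t)-f(t')|_{\la_J}.
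\end{gathered}
\]

\begin{lem}\label{holder}
We have $|\dot\la|+\la|\dot T|\ls\la^{2\sigma-2-2k}W(f)$ and
\[
L_J+R_J^{1/2}\operatorname{osc}_JT\ls R_J^{1/2+k+\sigma}\W_J .
\]
\end{lem}

\begin{proof}
A smooth function of size one at scale $X$ has $|\cdot|_*\sim X^{-1-k}$. Differentiating \eqref{fit} and using \eqref{WW} gives the first bound. It implies the second one on subintervals where $\la^2\ge R:=R_J$. Between the first and the last time at which $\la^2\le R$ we use \eqref{bilip}. For $\psi=\chi_R$ and for $\psi=x\chi_R/R$,
\[
|\ip f\psi|\ls R^{1/2+k+\sigma}\W_J,\qquad|\ip{Q(F)}\psi|\ls R^{\sigma-1-k}\W_J .
\]
The first estimate is needed only at those two times. For the second, recall that $Q(F)$ annihilates affine functions, and sum over the scales $X\gtrsim R$ of $\chi_R-1$ or $x(\chi_R-1)/R$. If $\sigma>k$, sum instead over the scales $X\ls R$ of $x\chi_R/R$. In that case we may assume $\la^2\le R$ between the two times, after enlarging $R$ by a fixed factor: indeed the bound already proved for small $\sigma$ gives $L_J\ls\ep_1R^{1/2}$.
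\end{proof}

\subsection{Pointwise bounds and a Lyapunov functional}
The bound \eqref{emb} degenerates for $x\ll\la^2$. We fill this gap by De Giorgi's method.

\begin{lem}\label{sup}
We have $F\ge0$ and $\la^2\|f\|_\infty\ls(\ep_1\la^{2k})^{2k}$.
\end{lem}

\begin{proof}
Write $F=F_+-g$ with $g=\max\{-F,0\}$. The function $F_+-M=\max\{f,-M\}$ has norm $\ls\ep_1$. The integrand of $\ip{Q(F_+)}{g/m}$ is nonnegative, because $F_+g=0$. So \eqref{nonlin} and Lemma \ref{coer} give $\frac{\mathrm d}{\mathrm dt}\ip g{g/m}\le C_{t_2}\ip g{g/m}$, and $g=0$.

Fix $t_1\le t_2$ and let $\kappa=\la(t_1)^2$. Measure $x$, $F$ and $t$ in the units $\kappa$, $\kappa^{-1}$ and $\kappa^{1+s}$, and work on $I=[t_1-1,t_1]\cap[0,\infty)$. By Lemma \ref{holder}, $\la$ changes by a factor $1+O(\ep_1)$ on $I$, and $|\partial_tM|\ls1$. In these units
\[
\ip{Q(F)}\psi=\iint\Big(-\mathcal K\,\Delta F+F(x+\delta)(\kappa+F(x))\,\Gamma\Big)\Delta\psi\dd x\dd\delta,
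\]
where, with $\Phi\sim\Phi_0(\min\{x,y\},\delta)$,
\[
\mathcal K=\int_{|y-x|>\delta}\Phi\,F(y+\delta)(\kappa+F(y))\dd y,\qquad\Gamma=\int_{|y-x|>\delta}\Phi\,\Delta F(y)\dd y .
\]
By \eqref{emb} we have $xF^2\ls1$ and $0\le\mathcal K\ls\Phi_0$, and $\mathcal K\gtrsim\Phi_0$ for $x+\delta<1$. Let $G(\delta)=\int\Phi_0(y,\delta)(\Delta F(y))^2\dd y$. In the original units $|F|_\la^2\ls\la^{-4k}$, so \eqref{lowpair} becomes $\int G\dd\delta\ls1$. By the Cauchy--Schwarz inequality, $\Gamma^2\ls(x+\delta)\Phi_0G$.

Put $\vartheta=(\ep_1\kappa^k)^2$. By \eqref{emb}, $|f|\le a_0:=C\vartheta^k$ for $x\ge\vartheta$. If $0\in I$ let $b=0$; then $|f_0|\le a_0$ everywhere. Otherwise let $b=t_1-t$; by induction over such time intervals we may assume $|f(t_1-1)|\le1$. For $a_0\le a\le1$, the function $\psi=(f-a-b)_+$ vanishes at the initial time of $I$, and $E=\{\psi>0\}\subset(0,\vartheta)$. As in Lemma \ref{coer},
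\[
\mathcal D:=\iint\Phi_0(\Delta\psi)^2\sim\iint_{x+\delta<1}\Phi_0(\Delta\psi)^2\gtrsim\int x^{-2k}\psi^2\dd x+\sup_xx^{1-2k}\psi^2 .
\]

Test the equation with $\psi$ and use $\Delta f\Delta\psi\ge(\Delta\psi)^2$. The terms containing $\Delta M$, $\partial_tM$ and $\dot b$ are $\ls\mathcal D^{1/2}|E|^{1/2}$. Since $F\ls1+\psi$, the term with $\Gamma$ is
\[
\ls\mathcal D^{1/2}\Big(|E|+\int\psi^2\dd x\Big)^{1/2}\ls\mathcal D^{1/2}|E|^{1/2}+\vartheta^k\mathcal D .
\]
Hence $\frac{\mathrm d}{\mathrm dt}\ip\psi\psi+c\mathcal D\le C|E|$. Let $\mu(a)=\sup_I\int_E\sqrt x\dd x$. Then $|E|\ls\mu(a)^{2/3}$ and $\ip\psi\psi\ls\mu(a)^{(1+4k)/3}\mathcal D$. It follows that
\[
(a'-a)^2\mu(a')\ls\mu(a)^{1+4k/3}\qquad(a'>a).
\]
Stampacchia's iteration \cite[Lemma II.B.1]{KS} gives $\mu(a)=0$ for $a=a_0+C\mu(a_0)^{2k/3}\ls\vartheta^k$. So $F$ is bounded on $I$, and the same argument now applies to $-f$.
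\end{proof}

\begin{lem}\label{lyap}
We have $\int_0^{t_2}|f|_\la^2\dd t\ls\ep^2$.
\end{lem}

\begin{proof}
Let $y(x,F)=e^{x+\la_\infty^2}F/(1+F)-1$ and
\[
H=\int_0^\infty\!\!\int_{M_\infty}^Fy(x,F')\dd F'\sqrt x\dd x\ge0 .
\]
Then $\dot H=\ip{Q(F)}y$. We have $H\le\ip{F-M_\infty}y$, and at $t=0$ this is $\ls\ip{A_\la A_{\la_\infty}e^{-x}}{y^2}\ls|\la-\la_\infty|^2+\ep^2\ls\ep^2$. Write
\[
y(x,F)=y(x,M)+\frac{b}{1+u}\,\frac fm,\qquad b=\frac{e^{x+\la_\infty^2}m}{(1+M)^2},\qquad u=\frac f{1+M}.
\]
Up to an affine function, $y(x,M)$ has $|\cdot|_*\ls(T-1)^2\ls\ep_1|f|_\la$, by \eqref{cons}. Also $|b-1|+\ell|b'|\ls\ep_1$. By Lemma \ref{sup} and \eqref{emb} we have $|u|\ls\ep_1^{2k}$, and on this range $u/(1+u)-u$ has Lipschitz constant $O(\ep_1^{2k})$. So $y$ differs from $f/m$ by an affine function and a term of norm $O(\ep_1^{2k})|f|_\la$. Lemma \ref{coer} and \eqref{nonlin} give $\dot H\le-c|f|_\la^2$.
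\end{proof}

\subsection{Oscillation in time}
On an interval $J$ we freeze $A$, $m$, $\E$, $\LL$ and $\Pi$ at $\la_J$. A bar denotes the value at a time when $\la=\la_J$.

\begin{lem}\label{two}
For $t\in J$ and $g=f-\bar f$ we have
\begin{equation}\label{dpar}
|T-\bar T|\ls\omega_J,\qquad|\Pi(g/m)|_*\ls\W_JL_J^{2\sigma}.
\end{equation}
Moreover $F-\bar F=m\xi+e$ and $Q(F)-Q(\bar F)=-\LL(m\xi)+r$, where $\E(\xi-g/m)^{1/2}\ls\ep_1\omega_J$ and, for all $R\le1$,
\[
|\ip r\psi|\ls\big(\ep_1\omega_J+\W_JL_J^{2\sigma}\big)\E(\psi)^{1/2},\qquad|\ip e\psi|\ls L_J^2R^{1/2+k}\|\psi\|_R .
\]
\end{lem}

\begin{proof}
Write $L=L_J$. The conservation laws and Lemma \ref{par} give $|T-\bar T|+\la-\la_J\ls\omega_J$. The weight $w=\min\{1,L^2A\}^\theta$ is admissible, and
\begin{equation}\label{core}
|wf|_{\la_J}\ls\W_JL^{2\sigma}.
\end{equation}
Indeed, if $L\ge\la_J$, then $\la\le2L$ and $w\ls w_{4L^2}$. Otherwise $\la\sim\la_J$ and $w\ls(L/\la)^{2\theta}w_{\la^2}$. Comparing the conditions \eqref{fit} at $\la$ and at $\la_J$ gives $|\Pi(f/m)|_*\ls(L/\la)\la^{2\sigma}\W_J$ in the second case, and $|\Pi(f/m)|_*\ls\la^{2\sigma}\W_J$ in the first. This proves \eqref{dpar}.

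We pass from $F$ to $\bar F$ by changing first $\la$, then $T$, then $f$. In the first two steps the terms without $f$ cancel, since $Q$ vanishes on equilibria. On $[x_1,\infty)$, the difference $M-M_{\la_J,T}$ obeys the bounds for a background with an extra factor $w(x_1)$. So \eqref{wt} and \eqref{core} bound the first step by $\W_JL^{2\sigma}|\psi|_*$. The second step is $\ls\ep_1\omega_J|\psi|_*$. By \eqref{nonlin}, the third is $-\ip{\LL g}\psi+O(\ep_1\omega_J|\psi|_*)$. In these bounds we may replace $\psi$ by $\psi-\Pi\psi$.

Next, let $e=M-M_{\la_J,T}-(\la-\la_J)\partial_\la M_{\la_J,T}$. At $\la_J$ we have
\[
\partial_TM=(x+\la_J^2)m+O(|T-1|e^{-3x/4}),\qquad\partial_\la M=-2\la_JTm+O(|T-1|e^{-3x/4}),
\]
and the derivatives of the remainders obey the same bounds. So $M-\bar M-e$ is $m$ times an affine function, plus a term of norm $\ls\ep_1\omega_J$. This gives the assertions about $\xi$ and $r$.

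Finally $|e|\ls L^2A^2e^{-3x/4}$. Also $|\ip e1|\ls L^2$, since the mass of $M_{\la,T}$ is smooth in $\la\ge0$. Let $\|\psi\|_R=1$. The Cauchy--Schwarz inequality bounds the part of $\ip e\psi$ on $\{x+\la_J^2\ge R\}$ by $CL^2R^{-1/4+(1+s)/2}=CL^2R^{1/2+k}$. It remains to treat $[0,R]$ when $R\ge\la_J^2$. Write $\Pi\psi=P_0+P_1x$. Lemma \ref{coer} and the $L^2$ bound on $[R/2,R]$ give
\[
|P_0|+R|P_1|\ls R^{1+k},\qquad\int_0^RA^2|\psi-P_0|\sqrt x\dd x\ls R^{1/2+k}.
\]
As $|\int_0^Re\sqrt x\dd x|\ls L^2R^{-1/2}$, the constant $P_0$ gives the same bound.
\end{proof}

We shall also change the parameter in the norm. If $t,t'\in I\subset J$, then
\begin{equation}\label{conv}
|f(t)-f(t')|_{\la_I}\ls|f(t)-f(t')|_{\la_J}+\W_JL_J^{2\sigma},
\end{equation}
and the same holds for $f(t)$ alone. Indeed, the norms are equivalent if $\la_I\le2\la_J$. Otherwise they are equivalent on $x\ge\la_I^2$, and on the rest we use the definition of $W$ and the bound $\la\ls L_J$.

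\begin{lem}\label{osc}
Put $B_J=\W_JL_J^{2\sigma}+R_J^{-1-k}L_J^2+\ep R_J^\sigma\mathbf 1_{\min J<0}$. If $K\ge4$ and $4K|I|\le1$, then
\begin{equation}\label{oscineq}
\omega_I\ls\sum_{n\ge0}\sup_J\Big((K^{-1}+K\ep_1)\,\omega_J+C_KB_J\Big),
\end{equation}
where $J$ runs over the intervals of length $2^{2-n}K|I|$ with right endpoint in $I$.
\end{lem}

\begin{proof}
Let $|J|=K\tau$. Let $\varphi$ be smooth and supported in the last subinterval of $J$ of length $\tau$, with $|\varphi^{(i)}|\ls\tau^{-i}$. We claim that
\begin{equation}\label{bump}
\Big|\int\varphi'f\dd t\Big|_{\la_J}\ls(K^{-1}+K\ep_1)\omega_J+C_KB_J .
\end{equation}
Let $\mathsf L\ge0$ be the self-adjoint operator of the form $\E$ in $L^2(m\sqrt x\dd x)$. For $\E(\psi)=1$ set
\[
\Theta(t)=\int_0^\infty\varphi(t+u)e^{-u\mathsf L}\psi\dd u,\qquad\Psi=(\beta\,\mathsf L\Theta)'.
\]
Here the cutoff $\beta(t)$ vanishes near $\min J$, equals $1$ on the right half of $J$, and satisfies $|\beta^{(i)}|\ls(K\tau)^{-i}$. Then $\Psi$ is supported in $J$, $\int\Psi\dd t=0$, and
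\[
-\Psi'+\mathsf L\Psi=\mathsf L\big(\varphi'\psi-(\beta'\Theta)'\big).
\]
Test \eqref{eq} with $\Psi$ and use Lemma \ref{two}. The constant term $Q(\bar F)$ drops out, and we find
\[
\int\varphi'\E(\xi,\psi)\dd t=\int\Big(\E\big(\xi,(\beta'\Theta)'\big)+\ip r\Psi+\ip{e+\min\{t,0\}Q(F_0)}{\Psi'}\Big)\dd t .
\]
The term with $Q(F_0)$ accounts for the extension to $t<0$. We may assume $\max J>0$, so that $|\min\{t,0\}|\le K\tau$. With $R^{1+s}=\tau$, the spectral theorem gives
\[
\E\big((\beta'\Theta)'\big)^{1/2}\ls\tau(K\tau)^{-2},\qquad\E(\Psi)^{1/2}\ls\tau^{-1},\qquad\|\Psi'\|_R\ls\tau^{-2}.
\]
For the last two bounds, note that the multiplier of $\mathsf L\Theta^{(i)}$ is $O(\tau^{-i}\min\{1,\tau\mathsf L\})$. By Lemma \ref{two} and \eqref{compat}, $\E(\int\varphi'\xi\dd t)^{1/2}$ is bounded by the right side of \eqref{bump}. Lemma \ref{coer} and \eqref{dpar} then prove \eqref{bump}.

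Now let $t,t'\in I$. Mollify $f$ backwards in time at the lengths $2^{-n}|I|$ and telescope. This writes $f(t)-f(t')$ as a sum of integrals $\int\varphi'f\dd t$, with at most two terms for each $\tau=2^{2-n}|I|$, $n\ge1$. All the corresponding intervals $J$ lie in the interval of length $4K|I|$ ending at $\max I$. Sum \eqref{bump} in the norm of that interval, and apply \eqref{conv}.
\end{proof}

\subsection{Closing the estimates}
For $t_1\le t_2$ let
\[
\W(t_1)=\sup_{[t_1,t_2]}W(f),\qquad\mathcal O(t_1)=\sup_{I\subset[t_1,t_2],\,|I|\le1}R_I^{-\sigma}\omega_I,\qquad N=\sup_{[0,t_2]}|f|_\la,
\]
and let $Z=\W+\mathcal O$. These are finite by the local theory.

\begin{lem}\label{close}
If $\ep_1$ is small and $0<d\le1$, then
\[
Z(t_1)\le\tfrac12Z(t_1-2d)+C\big(d^{-\gamma}N+\ep\mathbf 1_{t_1<2d}\big).
\]
\end{lem}

\begin{proof}
Lemma \ref{holder} and \eqref{boot} give $L_J\ls\ep_1R_J^{1/2+k}$. Hence $B_J\ls R_J^\sigma(\ep_1^{2\sigma}\W_J+\ep\mathbf 1_{\min J<0})$. We use \eqref{oscineq} if $4K|I|\le d$, and $\omega_I\le2N$ otherwise. This yields
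\begin{equation}\label{Oest}
\mathcal O(t_1)\le\big(CK^{\gamma-1}+C_K\ep_1^{2\sigma}\big)Z(t_1-d)+C_K\big(d^{-\gamma}N+\ep\mathbf 1_{t_1<d}\big).
\end{equation}

We estimate $W$ through \eqref{WW}. Let $\psi$ be at scale $X$ at time $t$, with $|\psi|_*\le1$. Put $R=K_1X$ with $K_1$ large, and $\tau=R^{1+s}$. If $\tau\ge d$, then $|\ip{Q(F)}\psi|\ls N\le R^\sigma d^{-\gamma}N$.

Otherwise let $J=[t-\tau,t]$. For small $\ep_1$ we have $L_J\ll X^{1/2}$, so $x+\la^2\sim X$ on the support of $\psi$ throughout $J$. Compare $Q(F(t))$ with its mean over $J$. Lemma \ref{two} and \eqref{compat} give
\[
|\ip{Q(F(t))}\psi|\ls\omega_J+B_J+\tau^{-1}|\ip{F(t)-F(t-\tau)}\psi| .
\]
Here $|\ip f\psi|\ls X^{1+s+\sigma}\W_J$ and $\ip{|\psi|}1\ls X^{5/2+k}$. By Lemma \ref{holder},
\[
|M(t)-M(t-\tau)|\ls X^{-3/2}R^{1/2+k+\sigma}\W_J
\]
on the support of $\psi$. So the last term is $\ls K_1^{\sigma-1-k}X^\sigma\W_J$. We conclude that
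\[
\W(t_1)\le\big(CK_1^{-1/2}+C_{K_1}\ep_1^{2\sigma}\big)\W(t_1-d)+C_{K_1}\big(\mathcal O(t_1-d)+d^{-\gamma}N+\ep\mathbf 1_{t_1<d}\big).
\]
Insert \eqref{Oest}. Then choose $K_1$, next $K$, and finally $\ep_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Lemma \ref{close} with $t_1=-\infty$ and $d=1$ gives $Z\ls N+\ep$. For $R\le1$, Lemma \ref{lyap} shows that every interval $[t-R^{1+s},t]$ contains a time at which $|f|_\la\le C_R\ep$. By \eqref{conv}, $N\ls R^\sigma Z+C_R\ep$. Taking $R$ small, we obtain
\begin{equation}\label{Z}
Z\ls\ep .
\end{equation}
This improves \eqref{boot}. By continuity, all the estimates hold on $[0,t_*)$ with $\ep_1=C\ep$, and \eqref{stab} follows.

Suppose $t_*=\infty$. The bound just used, with Lemma \ref{lyap}, gives $\limsup_{t\to\infty}|f|_\la\ls R^\sigma\ep$ for every $R$. So $|f|_\la\to0$, and \eqref{cons} gives (i).

Suppose $t_*<\infty$. By Lemma \ref{holder} and \eqref{Z}, $\la$ and $T$ have limits at $t_*$, and $f$ converges in $|\cdot|_0$. Assume that $\la$ has a positive limit. Then $F$ converges in the corresponding norm $|\cdot|_\la$. Testing the equation with $(F-F(t'))/m$ for a fixed $m$ shows that $F$ converges in $\V$. The solution could then be continued, a contradiction. Hence $\la\to0$, and Lemma \ref{holder} gives the stated bound on $\la$. By \eqref{emb}, $|f|\ls\ep x^kM$ for $\la^2\le x\le1$. Together with Lemma \ref{sup}, this proves \eqref{profile} and the assertions on $F^*$.

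Finally, $\la_\infty\ge C\ep$ prevents $\la\to0$, by \eqref{stab}. And \eqref{cons} gives $N_c^2t_*\ls\int_0^{t_*}|f|_\la^2\dd t\ls\ep^2$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We now assume $s\ge19/20$ and take $\theta=2/5$ and $\sigma=1/3$. The conclusions of Theorem \ref{thm1}, and \eqref{Z} for the small exponent, remain available.

\subsection{Lower bound near the Coulomb potential}
Let
\[
\E^0(u,\psi)=\int Su\,S\psi\,\frac{\mathrm d\Sigma}{x_1x_2x_3x_4},\qquad\|u\|_{(a)}=\big\|e^{-(1+k+a)y}u(e^y)\big\|_{H^s(\mathbb R_y)} .
\]
Lemma \ref{upper} and \eqref{wt} hold for $\E^0$ with the norm $\|\cdot\|_{(0)}$. To see this, repeat their proofs with $\ell=x$, $A=\hat A=M=1/x$ and $m=x^{-2}$, omitting the exponentials and the $1$ in $1+F$. In particular $|\E^0(u,\psi)|\ls\|u\|_{(a)}\|\psi\|_{(-a)}$ for $|a|\le2/5$. By homogeneity, $\E^0$ is a Mellin multiplier with the even symbol
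\[
\mathfrak m(z)=\iint_{x_3=1}S(x^{1+k+z})\,S(x^{1+k-z})\,\frac{\Phi\dd x\dd\delta}{x_1x_2x_4}.
\]

\begin{lem}\label{symbol}
For $s$ close to $1$, the only zeros of $\mathfrak m$ in $|\operatorname{Re}z|\le2/5$ are simple zeros at $\pm k$. Away from them, $|\mathfrak m(z)|\gtrsim(1+|z|)^{2s}$ in this strip.
\end{lem}

\begin{proof}
The constants in this proof are uniform in $s\ge19/20$. Let $\tau=\max\{1,|\operatorname{Im}z|\}$ and $\delta_0=x(1-x)/\tau$. The integrand is
\[
\ls x^{2k-1-1/5}\,\delta^{-1-2s}\min\{1,\tau\delta\}^2 .
\]
So $\mathfrak m$ is holomorphic, and the region $\delta>\delta_0$ contributes $O(\tau^{2s})$.

For $\delta<\delta_0$, replace $S(x^b)$ by $b\delta(1-x^{b-1})$, and replace $\Phi/(x_1x_2x_4)$ by $\frac{2^{1+2s}}{1+2s}x^{2k-1}\delta^{-1-2s}$. By Taylor's formula and \eqref{Phi}, the error is $\ls\tau^2x^{2k-1-1/5}\delta^{1-2s}(\delta/\delta_0)^{1/2}$. Its integral is $O(\tau^{2s})$. Moreover,
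\begin{gather*}
\int_0^{\delta_0}\delta^{1-2s}\dd\delta=\tau^{2s-2}\Big(\frac1{2-2s}+O\big(|\log(x(1-x))|\big)\Big),\\
\int_0^1x^{2k-1}(1-x^{k+z})(1-x^{k-z})\dd x=\frac{3(k^2-z^2)}{4k(9k^2-z^2)} .
\end{gather*}
Therefore, with $c_s\sim1$,
\[
\mathfrak m(z)=\frac{c_s\,\tau^{2s-2}}{1-s}\cdot\frac{\big((1+k)^2-z^2\big)(k^2-z^2)}{9k^2-z^2}+O(\tau^{2s}).
\]
For $s$ near $1$, the first term dominates outside the discs $|z\mp k|<1/40$. By Rouch\'e's theorem each disc contains exactly one zero. These zeros are $\pm k$, since $S(x)=0$.
\end{proof}

This lemma fixes $p_0$.

\begin{lem}\label{third}
For $1<p<p_0$, the estimate \eqref{ell} holds with $\sigma=1/3$.
\end{lem}

\begin{proof}
Let $h=f/m$, normalize $W'(\LL f)=1$, and put $Y=|w_{\la^2}h|_*$. By Lemma \ref{coer}, $|h|_*\ls1$.

\emph{Step 1: $|h|_{*,X}\ls X^\sigma+Y$ at every scale.} We may assume $8\la^2\le X\le1/4$. Let $r$ be a functional supported in $[X/8,4X]$, of norm one for $\|\cdot\|_{(0)}$. Divide its Mellin transform by $\mathfrak m$ and invert on a vertical line. For $a=0$ and for $3/10\le a<2/5$, this gives $\psi_a$ with
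\[
\E^0(\cdot,\psi_a)=r,\qquad\|\psi_a\|_{(-a)}\ls X^a .
\]
By Lemma \ref{symbol} and a shift of the contour, $\psi_a=\psi$ does not depend on $a\ge3/10$, and $\psi_0=\psi+bx$ with $|b|\ls1$. In particular $\|\chi\psi+bx\|_{(0)}\ls1$.

Let $u=\chi(1-\chi_{\la^2})h$. Then
\[
r(u)=\E(h,\chi\psi)+\E(u-h,\chi\psi)+(\E^0-\E)(u,\chi\psi)+\E^0(u,(1-\chi)\psi).
\]
We estimate the four terms in turn.
\begin{itemize}
\item The first is $\ls\sum_{X'}X'^\sigma|\chi\psi|_{*,X'}\ls X^\sigma$. Here we use values of $a$ on both sides of $\sigma$.
\item In the second, the part $\chi_{\la^2}h$ contributes $\ls Y\E^0(\chi\psi,\chi\psi)^{1/2}\ls Y$. The part $(1-\chi)h$ contributes $\ls X^\sigma$, by \eqref{wt} with $w=A^\sigma$.
\item The densities of $\E$ and $\E^0$ have ratio $1+O(\min\{1,\la^2/x_1\}^\theta+x_4^\sigma)$. The second and third bounds in \eqref{wt}, applied with $\chi\psi+bx$ and $\chi\psi$ respectively, show that the third term is $\ls Y+X^\sigma$.
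\item The fourth is $\ls\|u\|_{(0)}\|(1-\chi)\psi\|_{(0)}\ls X^\sigma$.
\end{itemize}
Step 1 follows by duality. Summing over the scales, we obtain
\begin{equation}\label{step1}
|w_Xh|_*\ls X^\sigma+\big(1+\log(X/\la^2)\big)Y .
\end{equation}

\emph{Step 2: $Y\ls\la^{2\sigma}$.} Let $X=K\la^2$ with $K$ large. We may assume $X\le1/4$. Apply \eqref{small} to $u=\chi_Xh$ with $v=\min\{1,\la^2/\ell\}^{\sigma_0}$, and use \eqref{wt} with $w=w_{\la^2}$:
\[
|vu|_*^2\ls\E(h,v^2u)-\E\big((1-\chi_X)h,v^2u\big)\ls\big(X^\sigma+K^{-\theta}|w_Xh|_*\,K^{\theta-\sigma_0}\big)|vu|_* .
\]
Hence, by \eqref{step1},
\[
Y\ls|vu|_*+K^{-\theta}|w_Xh|_*\ls X^\sigma+K^{-\sigma_0}(\log K)\,Y .
\]
The last term is absorbed for $K$ large. Inserting the result in \eqref{step1} proves the lemma.
\end{proof}

\subsection{The blow-up rate}

\begin{proof}[Proof of Theorem \ref{thm2}(i)]
The constants below may depend on a lower bound for $t_*$. By Lemma \ref{third}, Lemmas \ref{holder} and \ref{two}--\ref{close} hold with $\sigma=1/3$ on intervals of positive times, where \eqref{compat} is not needed. The quantity $Z(t_1)$ is finite for $0<t_1\le t_2<t_*$. Iterate Lemma \ref{close} from $t_1=t_*/2$, with $d=2^{-n}\min\{1,t_*/16\}$ at step $n\geq0$. This gives $Z(t_*/2)\ls\ep$, uniformly in $t_2$. Thus, for $J\subset[t_*/2,t_*)$,
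\begin{equation}\label{B}
L_J\ls\ep R_J^{5/6+k},\qquad B_J\ls\ep(L_J/\ep)^{2/3}.
\end{equation}
The second bound uses $\frac43(\frac56+k)\ge1+k$.

Suppose that $\la(t_*-d)\ls\ep d^a$ for some $a\in(0,1)$. By \eqref{B}, this holds for $a=(\frac56+k)/(1+s)$. Fix $0<b<2a/3$ and put $d_J=t_*-\min J$. Interpolating the two bounds on $L_J$ gives $B_J\ls\ep d_J^{\,b-\gamma'}|J|^{\gamma'}$ for a small $\gamma'\in(0,\gamma)$. Let $d_0=\min\{1,t_*/2\}$ and $\upsilon>0$, and consider the finite quantity
\[
\sup_{I\subset[t_*-d_0,t_*)}\frac{\omega_I}{(d_I+\upsilon)^{b-\gamma'}|I|^{\gamma'}} .
\]
Intervals with $d_I\ge d_0/(5K)$ contribute at most $C_K\ep$. For the others we use \eqref{oscineq}, in which $d_J\le5Kd_I$. The supremum reappears on the right with the factor $C(K^{-1}+K\ep)K^b$. This is below $1/2$ for $K$ large and $\ep$ small. Letting $\upsilon\to0$, we find
\begin{equation}\label{oscend}
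\omega_I+B_I\ls\ep d^b\qquad\text{for }I\subset[t_*-d,t_*).
\end{equation}

Let $R^{1+s}=d$ and $\psi_R=\psi(\cdot/R)$, where $\psi\in C_c^\infty[0,\infty)$ equals $1$ near $0$ and $\int\psi x^{-1/2}\dd x=0$. Then
\[
\ip{M_{\la,T}}{\psi_R}=-\pi T\la+O(\la^2R^{-1/2})+\ip{M_{0,T}-T/x}{\psi_R},
\]
and the last term has $T$-derivative $O(R^{3/2})$. By \eqref{oscend} and Lemma \ref{two}, the oscillations on $[t_*-d,t_*)$ satisfy
\[
\operatorname{osc}T\ls\ep d^b,\qquad\operatorname{osc}\ip f{\psi_R}\ls\ep d^bR^{1/2+k},\qquad\operatorname{osc}\ip{Q(F)}{\psi_R}\ls\ep d^bR^{-1-k}.
\]
Also $\la\ls R^{1/2+k}$, and $\la^2R^{-1/2}\ls\ep d^bR^{1/2+k}$ by the bound on $B_I$. Take the second difference of $\ip F{\psi_R}$ at the times $t_*-d$, $t_*-d/2$ and $t_*$. We obtain
\[
|\la(t_*-d)-2\la(t_*-d/2)|\ls\ep d^{a'},\qquad a'=b+c,\qquad c=\frac{1+2s}{4+4s}>\frac13 .
\]

Divide by $d$ and sum over dyadic values of $d$. If $a'<1$, we get $\la(t_*-d)\ls\ep d^{a'}$, and we repeat the argument with $a'$ in place of $a$. The map $a\mapsto2a/3+c$ has the attracting fixed point $3c>1$. So we reach $a'>1$ after finitely many steps, choosing $b$ to avoid $a'=1$. Then $\la(t_*-d)/d$ has a limit along each dyadic sequence.

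The same estimates apply to the times $t_*-d$, $t_*-\kappa d$ and $t_*$, for $1/2\le\kappa\le1$. They give $|\kappa\la(t_*-d)-\la(t_*-\kappa d)|\ls\ep d^{a'}$, so the limit $j\ge0$ is the same for all sequences. With $\nu=a'-1$,
\begin{equation}\label{rate}
\la(t_*-d)=jd+O(\ep d^{1+\nu}),\qquad0<d\le d_0 .\qedhere
\end{equation}
\end{proof}

\subsection{Positivity of $j$}

\begin{proof}[Proof of Theorem \ref{thm2}(ii)]
Consider $\E$ at $\la=0$, on the space $\V_0$ of functions $bx+h\in L^2(m_0\sqrt x\dd x)$ with $|h|_*<\infty$. By Lemma \ref{coer} it is a closed form, and the kernel of its operator $\mathsf L_0$ is spanned by $x$. The functional $\xi\mapsto\ip{m_0\xi}1$ is bounded on $\V_0$. Hence
\[
n(t)=\pi^{-1}\ip{m_0e^{-t\mathsf L_0}\xi_0}1
\]
is continuous on $[0,\infty)$ and analytic on $(0,\infty)$, with $n(0)=1$ and $n(\infty)=0$. It has at most countably many critical values. Choose $\mu$ so that $1-\mu$ is not one of them. Let $t_0$ be the first time with $n(t_0)=1-\mu$. Then $n'(t_0)<0$.

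Take any sequence of data with $\ep\to0$, $g_0(0)/\ep^2\to\mu^2$ and $\|g_0'-1+\ep\xi_0'\|_{C^1}=o(\ep)$. We have
\begin{equation}\label{mass}
\ip{M_{\la,T}}1=\ip{M_{0,T}}1-\pi T\la+O(\la^2).
\end{equation}
So $F_0$ has the energy of $M_{0,1}$ up to $o(\ep)$, and its mass is larger by $\pi(1-\mu)\ep+o(\ep)$. Thus $T_\infty=1+o(\ep)$, and the normalization $T_\infty=1$ preserves the assumptions on the sequence. Also $\la_\infty=0$ and $N_c=\pi(1-\mu)\ep+o(\ep)$. By Theorem \ref{thm1}, $t_*$ stays bounded and $\la\ls\ep$.

Put $\xi=(T-1)x+f/m_0$. Then $\xi=O(\ep)$ in $\V_0$. Here the $L^2$ bound for $x\ge1$ follows from $H\ls\ep^2$ in Lemma \ref{lyap}, since $\partial_Fy\sim e^x$ there. Let $\psi\in\V_0$. The proof of Lemma \ref{two}, with the small exponent $\sigma$, $\la_J=0$ and $\bar F=M_{0,1}$, gives
\[
\ip{Q(F)}\psi=-\E(\xi,\psi)+o(\ep)\|\psi\|_{\V_0}.
\]
Since $|F-M_{0,1}-m_0\xi|\ls\ep^2A_0^2e^{-3x/4}$, we also have
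\[
\ip{F-M_{0,1}}\psi=\ip{m_0\xi}\psi+O(\ep^2)\|\psi\|_{\V_0}.
\]
Test the equation on $[0,t]$ with $e^{-(t-t')\mathsf L_0}\psi$, for $\psi$ in the domain of $\mathsf L_0^2$. We obtain
\[
\ip{m_0(\xi(t)/\ep-e^{-t\mathsf L_0}\xi_0)}\psi\to0\qquad\text{uniformly in }t<t_* .
\]
These functionals are dense in the dual of $\V_0$, so the same holds with $\psi=1$. Conservation of mass and \eqref{mass} now yield
\[
\la(t)/\ep=n(t)-(1-\mu)+o(1)\qquad\text{uniformly in }t<t_* .
\]
Since $\la$ is positive before $t_*$ and tends to $0$ at $t_*$, we get $t_*\to t_0$. In \eqref{rate}, let first $\ep\to0$ and then $d\to0$. This shows that $j/\ep\to-n'(t_0)>0$.

The sequence was arbitrary. Hence, for each small $\ep$, we have $j>0$ on a whole neighbourhood of the stated datum. The convergence of the rescaled solution follows from \eqref{profile} and \eqref{stab}.
\end{proof}

\end{document}
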